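\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\PB{\overline{B}}
\def\PP{\overline{P}}

\begin{document}

\title{Fibrations over the circle for the pure cactus groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the real locus of the moduli space of stable rational curves with an even number of marked points fibres over the circle. When the number of points is odd, it has a circle-valued Morse function whose critical points all have the middle index. Up to a finite cover, such functions exist on the manifolds that classify the pure cactus groups of all finite Coxeter groups, and on the maximal wonderful model of every real hyperplane arrangement. The same method shows that every closed oriented manifold of odd dimension is dominated by an aspherical mapping torus. We also prove an analogous result for the planar pure braid groups.
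\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cactus groups}
The \emph{cactus group} $J_n$ is generated by involutions $s_I$, one for each interval $I\subseteq\{1,\ldots,n\}$ with at least two elements. If $\tau_I$ denotes the permutation that reverses $I$, the other relations are
$$s_I\, s_K=s_{\tau_I(K)}\,s_I\qquad\text{whenever } K\subset I \text{ or } K\cap I=\emptyset.$$
The \emph{pure cactus group} $\Gamma_{n+1}$ consists of the elements killed by the map $s_I\mapsto\tau_I$. Keeping only the intervals with two elements, we get the planar braid group $\PB_n$ and the planar pure braid group $\PP_n$.

The group $\Gamma_n$ is the fundamental group of $M_n=\overline{M}_{0,n}(\R)$, the real locus of the moduli space of stable rational curves with $n$ marked points. This is a closed connected aspherical manifold of dimension $n-3$ \cite{DJS1,DJS2}. Its Euler characteristic is zero for even $n$ and $\pm(n-2)!!\,(n-4)!!$ for odd $n$; see \cite{EHKR}.

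Mostovoy \cite{M} found a minimal presentation for $\PP_n$ and an explicit presentation for $\Gamma_n$. Both are necessarily large, and it is hard to read the structure of the groups from them. For the usual pure braids, which serve as a model for both families, the structure comes from fibrations of configuration spaces. The corresponding maps $M_{n+1}\to M_n$ have singular fibres. In this note we show that, nevertheless, $M_n$ is a bundle over the circle whenever its Euler characteristic allows it.

\subsection{Balanced functions}
Let $X$ be a closed manifold of dimension $d$. We call a smooth map $X\to S^1$ \emph{balanced} if all its critical points are non-degenerate and have index $d/2$.

For odd $d$ this means that there are no critical points, so a balanced function is a fibre bundle. For even $d$ it has $|\chi(X)|$ critical points, the least possible number for a Morse function, so it is perfect in the sense of \cite{BM}. The standard source of such functions is complex geometry: the real part of a holomorphic 1-form with non-degenerate zeros has only zeros of the middle index. This is used, for instance, in \cite{LP}.

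\subsection{A fibration for $M_n$}
Recall that $M_n$ is stratified by the dual trees of the curves.

\begin{thm}\label{main}
For each $n\geq 4$ there is a map $M_n\to S^1$ whose restriction to every closed stratum, including $M_n$ itself, is balanced. In particular, $M_n$ fibres over the circle if and only if $n$ is even.
\end{thm}

A group is of type $F_k$ if it has a classifying space with finite $k$-skeleton.

\begin{cor}\label{kernel}
For each $n\geq 4$ we have $\Gamma_n=K\rtimes\Z$ with the following $K$. If $n$ is even, $K$ is the fundamental group of a closed aspherical manifold of dimension $n-4$. If $n=2k+3$, then $K$ is of type $F_{k-1}$ and $H_k(K,\Q)$ is infinite-dimensional.
\end{cor}

The space $M_n$ is one of the wonderful models of De Concini and Procesi \cite{DCP}. For an arrangement of hyperplanes in $\R P^d$ with empty intersection, the \emph{maximal model} is obtained by blowing up all the intersections of the hyperplanes, and the \emph{minimal model} by blowing up only the irreducible ones. The maximal model is always aspherical. So is the minimal model for the mirrors of a finite irreducible Coxeter group $W$ of rank $d+1$, and its fundamental group is the pure cactus group of $W$ \cite{DJS1,DJS2}. For $W=S_{n-1}$ this model is $M_n$.

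\begin{thm}\label{models}
Let $X$ be the minimal model of a finite irreducible Coxeter group, or the maximal model of an arbitrary real hyperplane arrangement. Then some finite cover of $X$ has a balanced function. In particular, if $\dim X$ is odd, this cover fibres over the circle.
\end{thm}

The method also applies to right-angled Coxeter groups. A simple polytope $Q\subset\R^d$ with the facet inequalities $\ell_1\geq 0,\ldots,\ell_m\geq 0$ gives rise to the closed manifold
$$R(Q)=\{(q,x)\in\R^d\times\R^m \mid x_i^2=\ell_i(q)\text{ for all } i\},$$
whose homeomorphism type depends only on the combinatorial type of $Q$. A \emph{2-truncated cube} is a polytope obtained from a cube by successively cutting off faces of codimension two. Permutohedra, associahedra and, more generally, all flag nestohedra are combinatorially of this kind \cite{BV}. For such $Q$ the manifold $R(Q)$ is aspherical, and its fundamental group is the commutator subgroup of the right-angled Coxeter group of $Q$.

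\begin{thm}\label{cubes}
Every combinatorial type of 2-truncated cube is represented by a polytope $Q$ such that $R(Q)$ has a balanced function.
\end{thm}

Together with a theorem of Gaifullin \cite{Ga}, this gives

\begin{cor}\label{domination}
Every integral homology class of odd degree in a path-connected space has a non-zero multiple represented by a closed oriented aspherical manifold that fibres over the circle. In particular, every closed connected oriented manifold of odd dimension receives a map of non-zero degree from such a manifold.
\end{cor}

For planar braids the answer has period four. Let $\nu\colon\PP_n\to\Z$ be the sum of the $\binom n3$ homomorphisms $\PP_n\to\PP_3\cong\Z$ that forget all the strands but three.

\begin{thm}\label{planar}
Let $n\geq 3$ and $k=\lfloor n/4\rfloor$. If $n\equiv 3\pmod 4$, the group $\ker\nu$ has a finite classifying space. Otherwise, $\ker\nu$ is of type $F_{k-1}$, the space $H_k(\ker\nu,\Q)$ is infinite-dimensional, and no epimorphism $\PP_n\to\Z$ has a kernel with a finite classifying space.
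\end{thm}

In dimension three, fibring up to a finite cover is well understood. For example, the cactus groups are virtually special \cite{Gen1}, so a finite cover of $M_6$ fibres by Agol's criterion \cite{A}. This criterion fails in higher dimensions: there are closed aspherical 7-manifolds coming from right-angled Coxeter groups with no fibred finite cover \cite{AOS1,AOS2}. Fibrations have to be found by other means, as Italiano, Martelli and Migliorini did for certain hyperbolic 5-manifolds \cite{IMM}. We know of no earlier fibration of $M_n$, or of a finite cover of it, for $n\geq 8$.

The work closest to ours is that of Avramidi, Okun and Schreve \cite{AOS2}. They prove, by means of skew fields, that the $L^2$-Betti numbers of the manifolds in Theorem~\ref{cubes} vanish outside the middle dimension. They remark that for the three-dimensional permutohedron this also follows from virtual fibring, and that they know no such proof in higher dimensions. Theorem~\ref{cubes} supplies one; see Remark~\ref{covers}.

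Our proofs rest on a single observation. When a function is pulled back to a family of nodal real curves, or to a blow-up with a centre of codimension two, each new critical point is an old one with a saddle $uv$ added to it. Towers of such maps are known from the computation of Chow rings. They were used by Keel \cite{Ke} for $\overline M_{0,n}$ and they underlie the semi-small decomposition of Braden, Huh, Matherne, Proudfoot and Wang \cite{BHMPW}. A condition on building sets close to the hypothesis of Lemma~\ref{order} appears in the work of Coron, Ferroni and Li \cite{CFL} on $\gamma$-positivity.

We do not describe all the cohomology classes of $M_n$ that come from fibrations. Nor do we know whether the finite cover in Theorem~\ref{models} is ever needed.

\section{Balanced forms}

\subsection{Families of submanifolds}
In this section, manifolds and submanifolds are smooth and closed. They may be disconnected, but all their components have the same dimension. A \emph{family} in $X$ is a finite set $\F$ of submanifolds of $X$; no condition is imposed on their intersections.

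A closed 1-form $\omega$ on $X$ with rational periods is \emph{balanced on $\F$} if, for each $S\in\F$, all the zeros of $\omega|_S$ are non-degenerate and have index $\frac12\dim S$. If $\dim S=0$, each point of $S$ counts as such a zero. A positive integer multiple of $\omega$ is then the differential of a map $X\to\R/\Z$ which is balanced on every member of $\F$. The condition on the zeros is preserved by $C^1$-small changes of $\omega$ among closed forms.

\begin{lem}\label{generic}
Let $\omega$ be balanced on $\F$. After adding an exact form to $\omega$, we can assume in addition that $\omega|_S$ has no zeros on $Z$ whenever $Z\subset S$ are members of $\F$ with $\dim Z<\dim S$.
\end{lem}

\begin{proof}
Embed $X$ in $\R^N$ and set $\omega_a=\omega+d\langle a,\cdot\rangle$ for $a\in\R^N$. The pairs $(x,a)\in Z\times\R^N$ such that $\omega_a$ vanishes on $T_xS$ form an affine bundle over $Z$ of rank $N-\dim S$. Its total space has dimension less than $N$, so its image in $\R^N$ has measure zero. Choose a small $a$ outside these finitely many images.
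\end{proof}

\subsection{Lifting a balanced form}
Let $\F$ and $\F'$ be families in $X$ and $X'$. We say that a smooth map $p\colon X\to X'$ is \emph{elementary} if each $S\in\F$ is mapped into some $S'\in\F'$ in the following way. For each point of $S$ there are coordinates centred at this point and at its image in which $p\colon S\to S'$ is one of the maps
\begin{itemize}
\item[(a)] $z\mapsto z$;
\item[(b)] $(z,u)\mapsto z$;
\item[(c)] $(z,u,v)\mapsto(z,uv)$;
\item[(d)] $(z,u,v)\mapsto(z,u,uv)$.
\end{itemize}
Here $u,v\in\R$ and $z$ is a vector. In the cases (c) and (d) we require that the coordinate subspace of the variables $z$ in $S'$ coincide, near the origin, with some member $Z\subset S'$ of $\F'$.

If $\dim S=\dim S'+1$, the fibres of $S\to S'$ over the regular values are unions of circles. We call these circles \emph{vertical}.

\begin{lem}\label{lift}
Let $p\colon X\to X'$ be elementary. Suppose that $\eta_1,\ldots,\eta_r$ are closed 1-forms on $X$ with rational periods such that, on every vertical circle, each $\eta_i$ is either identically zero or nowhere zero, and at least one of them is nowhere zero. If $X'$ has a form balanced on $\F'$, then $X$ has a form balanced on $\F$.
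\end{lem}

\begin{proof}
Take a form $\omega$ balanced on $\F'$, as in Lemma~\ref{generic}. We first describe the zeros of $p^*\omega|_S$ for $S\in\F$. Let $x$ be such a zero. Write $\omega|_{S'}=df$ near $p(x)$ and use the coordinates centred at $x$.

In the case (a), the zero $x$ is non-degenerate and has the middle index.

In the cases (c) and (d), the derivatives of $f$ in the variables $z$ vanish at $p(x)$. Therefore $p(x)$ is a zero of $\omega|_Z$, and the quadratic part $q(z)$ of $f|_Z$ is non-degenerate of signature zero. In the case (d), the derivative of $f$ in the next-to-last coordinate vanishes as well. Since $\omega|_{S'}$ has no zeros on $Z$, in both cases the derivative $c$ of $f$ in the last coordinate is non-zero. The quadratic part of $f\circ p$ at $x$ is
$$q(z)+c\,uv\qquad\text{or}\qquad q(z)+u\,(cv+l(z,u)),$$
respectively, where $l$ is linear. Both forms are non-degenerate of signature zero. So $x$ again is non-degenerate and has the middle index.

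In the case (b), the point $p(x)$ is a zero of $\omega|_{S'}$. There are finitely many of these. They lie on none of the submanifolds $Z$, so they are regular values of $S\to S'$, and their preimage in $S$ is a finite union of vertical circles.

Thus the zero set of $p^*\omega|_S$ consists of non-degenerate points of the middle index and finitely many vertical circles. Collect these circles for all $S\in\F$ and set $\eta=\sum_i\delta^i\eta_i$. If the rational number $\delta>0$ is small, then on each of these circles the first non-zero term dominates the others, so $\eta$ has no zeros along any of them.

We claim that $p^*\omega+\varepsilon\eta$ is balanced on $\F$ for small rational $\varepsilon>0$. Each of our circles in $S$ has an open neighbourhood in $S$ on which the kernel of $d(p|_S)$ is a line field and $\eta$ is non-zero on this field. The form $p^*\omega$ vanishes on the field, so $(p^*\omega+\varepsilon\eta)|_S$ has no zeros in the neighbourhood for any $\varepsilon\neq 0$. On the compact complement of these neighbourhoods, all the zeros of $p^*\omega|_S$ are non-degenerate and have the middle index. This remains true after a small perturbation.
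\end{proof}

\section{The real moduli spaces}

\subsection{Forgetting a point}
We recall two facts due to Knudsen \cite{Kn}; see also \cite[Section~1]{Ke}.

The closed strata of $M_n$ are indexed by the trees $T$ with $n$ labelled leaves whose inner vertices have valence at least three. The stratum $M_T$ is a submanifold isomorphic to the product of the spaces $M_{|v|}$, where $|v|$ runs over the valences of the inner vertices. We write $\F_n$ for the family of all closed strata, including $M_n$.

The map $p\colon M_{n+1}\to M_n$ that forgets the last point is the universal curve. It is a submersion away from the nodes of its fibres. Near a node it has the form $(z,u,v)\mapsto(z,uv)$, where the last coordinate on $M_n$ is an equation of the boundary divisor along which the node persists. Since the marked points are real, complex conjugation preserves each component of a fibre. Hence the nodes and their branches are real, and these coordinates can be chosen real.

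\begin{lem}\label{forget}
The map $p\colon M_{n+1}\to M_n$ is elementary with respect to $\F_{n+1}$ and $\F_n$. Every vertical circle is an irreducible component of a fibre of $p$.
\end{lem}

\begin{proof}
Consider a stratum $M_T\subseteq M_{n+1}$, and let $v$ be the vertex of $T$ adjacent to the leaf $n+1$.

If $|v|=3$, remove this leaf and erase the resulting vertex of valence two. The other vertices do not change, and $p$ maps $M_T$ diffeomorphically onto the stratum of the new tree.

If $|v|=m+1\geq 4$, write $M_T=M_{m+1}\times L$, where $L$ is the product over the other vertices. Then $p$ maps $M_T$ onto the stratum $M_m\times L$ by the forgetful map in the first factor. This map is of type (b) away from the nodes. At a node it is of type (c), with $Z=D\times L$ for a boundary divisor $D\subset M_m$, and $Z$ belongs to $\F_n$. Along a vertical circle the last point runs over the component of the curve that corresponds to $v$.
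\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We construct a form balanced on $\F_n$ by induction, starting with the zero form on the point $M_3$.

For $i<j<k\leq n$, let $\lambda_{ijk}\colon M_{n+1}\to M_4=\R P^1$ be the cross-ratio of the points $i,j,k,n+1$. Let $\eta_{ijk}$ be the pullback under $\lambda_{ijk}$ of a nowhere zero 1-form with period one. On a fibre of $p$, the map $\lambda_{ijk}$ sends isomorphically onto $\R P^1$ the unique component on which the points $i,j,k$ have distinct projections. It is constant on the other components. Every component has at least three special points, so it is mapped isomorphically by some $\lambda_{ijk}$. By Lemma~\ref{forget}, the forms $\eta_{ijk}$ satisfy the hypothesis of Lemma~\ref{lift}, and this gives the induction step.

For even $n$ the resulting map $M_n\to S^1$ is a submersion of a closed manifold, hence a fibre bundle. For odd $n$ there is no fibration since $\chi(M_n)\neq 0$.
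\end{proof}

\subsection{The spaces $M_n$ with $n\leq 9$}
The proof shows that the critical points on $M_{n+1}$ correspond to the critical points on the boundary divisors of $M_n$. The circle $M_4$ has three boundary points, and they produce three saddles on the surface $M_5$. The ten boundary divisors of $M_5$ are circles, which carry no critical points, so $M_6$ fibres. The divisors of $M_6$ are 15 copies of $M_5$ and 10 tori, which gives $45$ critical points on $M_7$. The divisors of $M_7$ have dimension three, so $M_8$ fibres. Finally, $M_8$ has 28 divisors $M_7$, 56 divisors $M_4\times M_6$ and 35 divisors $M_5\times M_5$, so there are $28\cdot 45+35\cdot 9=1575$ critical points on $M_9$. The numbers $3$, $45$ and $1575$ agree with the formula for the Euler characteristic.

\subsection{Finiteness properties}
\begin{proof}[Proof of Corollary~\ref{kernel}]
A balanced function $f\colon M_n\to S^1$ has no local minima, so it does not lift to $\R$. Lifting it to a finite cover of $S^1$, we can assume that $f_*\colon\Gamma_n\to\Z$ is onto. The corresponding infinite cyclic cover of $M_n$ is a classifying space for $K=\ker f_*$.

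Let $\Sigma$ be a regular level of $f$. For even $n$ the cover is $\Sigma\times\R$. For $n=2k+3$ the critical points of both $f$ and $-f$ have index $k$, and they exist because $\chi(M_n)\neq 0$. Up to homotopy, the cover is then obtained from $\Sigma$ by attaching infinitely many $k$-cells. It has finitely many cells of all other dimensions, and both claims about $K$ follow.
\end{proof}

\begin{rem}\label{covers}
Let $X$ be any closed manifold with a balanced function and let $\Sigma$ be a regular level. The $m$-fold cyclic cover of $X$ is obtained, up to homotopy, from $\Sigma$ by attaching $m|\chi(X)|$ cells of the middle dimension and one cylinder $\Sigma\times[0,1]$. The number of its cells outside the middle dimension does not depend on $m$. Since $L^2$-Betti numbers are bounded by the numbers of cells and are multiplicative in covers, those of $X$ vanish outside the middle dimension. We also see that for $n\geq 8$ the group $\Gamma_n$ has subgroups of every finite index presented with a bounded number of generators and relations.
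\end{rem}

\section{The wonderful models}

\subsection{Building sets}
A finite set $\G$ of non-zero subspaces of a real vector space $V$ is a \emph{building set} if each sum $F$ of members of $\G$ is the direct sum of the maximal members of $\G$ contained in $F$. Let $Y^\circ(\G)$ be the image of
$$\{x\in V^*\mid x|_G\neq 0\text{ for all } G\in\G\}\longrightarrow\prod_{G\in\G}\P(G^*),$$
viewed as a map of algebraic varieties over $\R$, and let $Y(\G)$ be its Zariski closure. This variety is irreducible. Its dimension is the sum of the numbers $\dim G-1$ over the maximal $G\in\G$.

For $G,H\in\G$ define a subspace $G^H$ of $H\oplus V/H$ by
$$G^H=G\ \text{ if } G\subseteq H,\qquad G^H=(G+H)/H\ \text{ otherwise}.$$
The surjection $G\to G^H$ gives an embedding $\P((G^H)^*)\to\P(G^*)$. We need the following result of De Concini and Procesi \cite[Section~4]{DCP}; our conventions are those of \cite{R}.

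\begin{thm}\label{dcp}
The variety $Y(\G)$ is smooth, and the complement of $Y^\circ(\G)$ in it is a union of irreducible divisors $D_H$ indexed by the non-maximal $H\in\G$. The subspaces $G^H$ form a building set $\G^H$, and the above embeddings identify $Y(\G^H)$ with $D_H$.
\end{thm}

An arrangement of hyperplanes in $\P(V^*)$ is given by vectors that span $V$. A subspace spanned by some of these vectors is a \emph{flat}. The maximal model is the set of real points of $Y(\G)$, where $\G$ consists of all non-zero flats. For a Coxeter group with the root system $\Phi$, the minimal model corresponds to the building set of \emph{irreducible} flats, that is, the non-zero flats $G$ for which the root system $\Phi\cap G$ is irreducible.

\subsection{Admissible sequences}
Let $G_1,\ldots,G_N$ be a list of the members of a building set, possibly with repetitions, and put $G_0=0$. Call this sequence \emph{admissible} if, for each $k\geq 1$, among the terms $G_0,\ldots,G_{k-1}$ contained in $G_k$ there is one, $A_k$, that contains all the others, and
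$$\dim G_k/A_k\leq 1.$$

\begin{lem}\label{admissible}
Let $G_1,\ldots,G_N$ be admissible. Then each of its initial segments is admissible, and so is the sequence $G_1^H,\ldots,G_N^H$ for every non-zero term $H$.
\end{lem}

\begin{proof}
We begin with an observation.

\smallskip
($*$) \emph{For each term $G_r$ and each $j$, there is a greatest one among the terms $G_0,\ldots,G_j$ contained in $G_r$.}
\smallskip

This is clear for $r\leq j$. For $r>j$ we can replace $G_r$ by the earlier term $A_r$ and use induction on $r$.

Let $F$ be a sum of some of $G_1,\ldots,G_j$. Write $F=K_1\oplus\cdots\oplus K_s$, where the $K_a$ are the maximal terms of the whole sequence contained in $F$. Let $K_a'\subseteq K_a$ be the term given by ($*$). Each of $G_1,\ldots,G_j$ that lies in $F$ lies in some $K'_a$. Hence the $K_a'$ span $F$, and $K'_a=K_a$. This shows that $G_1,\ldots,G_j$ form a building set, which proves the first claim.

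The subspaces $G_k^H$ form a building set by Theorem~\ref{dcp}. The remaining condition is clear if $G_k\subseteq H$, or if $G_k^H$ repeats an earlier term of the new sequence. Assume that neither is the case, and let $G_i^H\subseteq G_k^H$ with $1\leq i<k$. Then $G_i$ lies in $F=G_k+H$, but not in $H$. We claim that $G_i\subseteq G_k$.

Since $F$ is a sum of two terms, either $F$ is itself a term, or $G_k$ and $H$ are the only maximal terms contained in $F$. In the second case the claim is immediate. In the first case, let $K$ be the greatest of the terms $G_0,\ldots,G_k$ contained in $F$. Then $G_k\subseteq K\subseteq F$, so that $K^H=G_k^H$. As $G_k^H$ is not a repetition, $K=G_k$, and again $G_i\subseteq G_k$.

It follows that $G_i^H\subseteq(A_k+H)/H$. The latter subspace is either zero or the earlier term $A_k^H$, and its codimension in $G_k^H$ is at most one.
\end{proof}

An admissible sequence thus gives a tower of smooth varieties
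$$Y_N\to\cdots\to Y_1\to Y_0=\text{point},\qquad Y_k\subseteq\P(G_1^*)\times\cdots\times\P(G_k^*),$$
where $Y_k\cong Y(\{G_1,\ldots,G_k\})$ and each map $p$ forgets the last coordinate. Let $X_k$ be the manifold of real points of $Y_k$.

We say that a submanifold $S_k\subseteq X_k$ is \emph{linear} if there are submanifolds $S_j\subseteq X_j$ for $j<k$, with $p(S_{j+1})\subseteq S_j$, such that the tower $S_k\to\cdots\to S_0$ is diffeomorphic to the real tower of some admissible sequence of length $k$. Then $S_{k-1}$ is also linear. A submanifold of $S_j$ which is linear for this smaller tower is linear in $X_j$.

For example, let $D_H$ be a boundary divisor of $Y_k$. The embeddings $\P((G_i^H)^*)\to\P(G_i^*)$ identify the tower of the admissible sequence $G_1^H,\ldots,G_k^H$ with the tower formed by $D_H$ and its images in the varieties $Y_j$. Therefore the real points of each of these images form a linear submanifold.

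\begin{lem}\label{step}
The map $p\colon X_k\to X_{k-1}$ is a diffeomorphism, a circle bundle, or the blow-up of a disjoint union of linear submanifolds of codimension two. In the last two cases, $X_k$ embeds over $X_{k-1}$ into the circle bundle $\P(L\oplus\R)$ for some real line bundle $L$.
\end{lem}

\begin{proof}
If $G_k$ is a repetition or a line, then $p$ is an isomorphism. Otherwise, $A=A_k$ is a non-zero hyperplane in $G_k$. The $A$-coordinate of a point $y\in Y_{k-1}$ is a line $L_y\subseteq A^*$. The variety $Y_k$ is contained in
$$B=\{(y,[x])\in Y_{k-1}\times\P(G_k^*)\mid x|_A\in L_y\}.$$
A splitting $G_k^*=A^*\oplus\R$ identifies $B$ with the projectivization of the sum of $L$ and a trivial line bundle.

Suppose first that $G_k$ lies in no earlier term. Then it is maximal among $G_1,\ldots,G_k$. Since the maximal terms form a direct sum, each earlier term that meets $A$ non-trivially lies in $G_k$, and hence in $A$. So the list of maximal terms changes only by the replacement of $A$ with $G_k$. It follows that $\dim Y_k=\dim Y_{k-1}+1$ and $Y_k=B$.

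Now suppose that $G_k$ lies in an earlier term. On $Y_k^\circ$, the coordinate of that term determines the last coordinate. Therefore $p$ is injective on $Y_k^\circ$, and $Y_k$ is a divisor in $B$ of degree one on the fibres. Over a small open subset of $Y_{k-1}$ it has an equation $sb-ta=0$, where $[s:t]$ is a coordinate on the fibre and $a,b$ are regular functions defined over $\R$.

Over a point of $Z=\{a=b=0\}$ the whole fibre lies in $Y_k$, and the differential of the equation is $s\,db-t\,da$. Since $Y_k$ is smooth, this differential is non-zero for all $[s:t]$. So $da$ and $db$ are independent along $Z$, and $p$ is the blow-up of the smooth subvariety $Z$, which is empty or has codimension two. As $p$ is injective on the open set $Y_k^\circ$, the exceptional divisor is disjoint from this set. Hence its components are among the divisors $D_H$, and the components of $Z$ are their images.
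\end{proof}

\begin{thm}\label{general}
If a building set $\G$ can be listed as an admissible sequence, then the manifold of real points of $Y(\G)$ has a finite cover with a balanced function.
\end{thm}

\begin{proof}
We show by induction on $k$ that, for each family $\F$ of linear submanifolds of $X_k$, there is a finite cover of $X_k$ with a form balanced on the preimages of the members of $\F$. The case $k=0$ is trivial, and the theorem is the case $k=N$, $\F=\{X_N\}$.

For each $S\in\F$ fix a tower $S=S_k\to S_{k-1}\to\cdots$ as in the definition of a linear submanifold, and apply Lemma~\ref{step} to it. Let $\F'$ consist of all the $S_{k-1}$, together with the linear submanifolds that make up the centres of those maps $S_k\to S_{k-1}$ which are blow-ups. This is a family of linear submanifolds of $X_{k-1}$. The map $p$ is elementary with respect to $\F$ and $\F'$, with the local forms (a), (b) and (d).

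Take a cover $\widehat X_{k-1}$ and a form provided by the induction hypothesis for $\F'$. If $p\colon X_k\to X_{k-1}$ is a diffeomorphism, we are done. Otherwise, after passing to a further double cover, we can assume that the bundle $L$ of Lemma~\ref{step} is trivial on $\widehat X_{k-1}$. The induced cover of $X_k$ is then a submanifold
$$\widehat X_k\subseteq\widehat X_{k-1}\times\R P^1.$$
Its projection to $\widehat X_{k-1}$ is elementary with respect to the preimages of $\F$ and $\F'$. Every vertical circle is an embedded circle in some $\{y\}\times\R P^1$, so it is equal to this fibre. Lemma~\ref{lift} now applies, with $\eta_1$ pulled back from $\R P^1$.
\end{proof}

\subsection{Ordering the flats}
Let $\alpha_1,\ldots,\alpha_m$ be the vectors that define an arrangement. For a flat $G$, denote by $G[j]$ the span of those $\alpha_i\in G$ for which $i\leq j$.

\begin{lem}\label{order}
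Let $\G$ be a building set of flats such that $G[j]\in\G\cup\{0\}$ for all $G\in\G$ and all $j$. Then $\G$ can be listed as an admissible sequence.
\end{lem}

\begin{proof}
Let $t(G)$ be the least $j$ with $G[j]=G$. List $\G$ by increasing $t$ and, for equal values of $t$, by decreasing dimension. If $t(G)=j$, the subspace $A=G[j-1]$ has codimension one in $G$, and it is either zero or an earlier term. Any earlier term $K$ contained in $G$ has smaller dimension than $G$. Therefore $t(K)<j$, and $K\subseteq A$.
\end{proof}

Now let $\Phi$ be the system of unit roots of a finite Coxeter group. Choose a vector $v$ such that the numbers $(\alpha,v)$, $\alpha\in\Phi$, are distinct. Call a root $\alpha$ positive if $(\alpha,v)>0$, and number the positive roots so that
$$(\alpha_1,v)>(\alpha_2,v)>\cdots>(\alpha_m,v).$$

\begin{lem}\label{roots}
If $G$ is an irreducible flat, then each $G[j]$ is zero or irreducible.
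\end{lem}

\begin{proof}
The sum of two irreducible flats with a common root is irreducible. So, by induction on $j$, it is enough to show the following: for each positive root $\beta$ of $\Psi=\Phi\cap G$ other than the first one, there is an earlier root $\gamma\in\Psi$ such that $\beta$ and $\gamma$ span an irreducible plane.

Suppose that $(\beta,\alpha)<0$ for some simple root $\alpha$ of $\Psi$. Then the reflected root $\gamma=\beta-2(\beta,\alpha)\alpha$ comes earlier than $\beta$. The plane spanned by $\beta$ and $\gamma$ is also spanned by the non-orthogonal roots $\alpha$ and $\beta$, so it is irreducible.

Otherwise, $\beta$ lies in the closed fundamental chamber of $\Psi$. So does the first root $\gamma$ of $\Psi$, since the previous argument would otherwise produce an earlier one. In an irreducible root system, any two non-zero vectors in the closed chamber have positive inner product, because all the entries of the inverse of the Gram matrix of the simple roots are positive. Thus $\beta$ and $\gamma$ are not orthogonal.
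\end{proof}

\begin{proof}[Proof of Theorem~\ref{models}]
The set of all non-zero flats satisfies the hypothesis of Lemma~\ref{order} for any order of the hyperplanes. The set of irreducible flats of a Coxeter group satisfies it by Lemma~\ref{roots}. In both cases Theorem~\ref{general} applies.
\end{proof}

\section{The truncated cubes}

The group $(\Z/2\Z)^m$ acts on $R(Q)$ by changing the signs of the $x_i$. For a set $I$ of indices, let $R_I\subseteq R(Q)$ be given by the equations $x_i=0$, $i\in I$. Since $Q$ is simple, the functions $x_i$ that vanish at a point form a part of a coordinate system near this point. So the non-empty $R_I$ form a family of submanifolds, which we denote by $\F(Q)$.

\begin{proof}[Proof of Theorem~\ref{cubes}]
We construct a form balanced on $\F(Q)$ by induction on the number of truncations. If $Q$ is a cube, $R(Q)$ is a torus and each $R_I$ is a union of parallel coordinate subtori. The sum of the normalized angle forms has no zeros on those of positive dimension.

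Suppose that we have such a form for $Q$ and that the facets $1$ and $2$ meet. Set $w=x_1+ix_2$ and $Z=R_{\{1,2\}}$. Zero is a regular value of $w$. Using an invariant metric, for small $\rho$ we can identify the set $\{|w|<\rho\}$ equivariantly with the product of $Z$ and a disc, so that $w$ is the projection to the disc. The submanifolds $R_I$ are fixed sets of subgroups, so they are products in this neighbourhood.

Let $Q^+$ be cut out of $Q$ by the inequality $\ell_0=\ell_1+\ell_2-\delta\geq 0$, where $0<\delta<\rho^2$ is small. Then
$$R(Q^+)=\{(y,x_0)\in R(Q)\times\R\mid x_0^2=|w(y)|^2-\delta\}.$$
The part of this manifold where $|w|<\rho$ is $Z\times S^1\times(-c,c)$, with $c^2=\rho^2-\delta$ and the coordinates $z$, $\theta=\arg w$, $x_0$. Choose an odd diffeomorphism $g\colon(-c,c)\to(-\rho,\rho)$ such that $g(t)=\sqrt{t^2+\delta}$ for $t$ near $c$, and set
$$p(z,\theta,x_0)=(z,\,g(x_0)e^{i\theta}).$$
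This extends to a smooth map $p\colon R(Q^+)\to R(Q)$. Outside the neighbourhood, it sends $(y,x_0)$ to $y$ if $x_0>0$, and to $y$ with the signs of $x_1$ and $x_2$ changed if $x_0<0$.

Let us check that $p$ is elementary. Consider a member $R^+_I$ of $\F(Q^+)$; the set $I$ contains at most one of the indices $1,2$. If $0\notin I$, then $R_I^+$ is mapped to $R_I$, by a local diffeomorphism away from $x_0=0$. Along $x_0=0$ the map is of type (a) if $I$ contains $1$ or $2$, and otherwise of type (d) with the centre $R_{I\cup\{1,2\}}$. If $0\in I$, then $R_I^+$ is mapped to $R_{(I\setminus\{0\})\cup\{1,2\}}$. This map is of type (a) if $I$ contains $1$ or $2$, and of type (b) otherwise.

The vertical circles are the circles $\{z\}\times S^1\times\{0\}$. Since $w$ has no zeros on $R(Q^+)$, the form $\frac1{2\pi}d\arg w$ is defined everywhere, and it is nowhere zero on these circles. It remains to apply Lemma~\ref{lift}.
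\end{proof}

\begin{proof}[Proof of Corollary~\ref{domination}]
The Tomei manifold of dimension $d$ consists of the real symmetric tridiagonal matrices of size $d+1$ with a fixed simple spectrum. Gaifullin \cite{Ga} proved that each integral homology class of degree $d$ in a path-connected space has a non-zero multiple represented by a connected finite cover of this manifold. The Tomei manifold is oriented and aspherical, and it is homeomorphic to the quotient of $R(Q)$ by a free action of a finite group, where $Q$ is a combinatorial permutohedron; see \cite{DJ,Ga}. Take a common finite cover of Gaifullin's manifold and of $R(Q)$. It still represents a non-zero multiple of the class, and for odd $d$ it fibres over the circle by Theorem~\ref{cubes}.
\end{proof}

\section{A fibration for the planar pure braid group}

Here a standard splitting of a right-angled Coxeter group is sufficient. The group $\PB_n$ is generated by involutions $\sigma_1,\ldots,\sigma_{n-1}$, subject only to the relations $\sigma_i\sigma_j=\sigma_j\sigma_i$ for $|i-j|>1$. The groups $\PP_0$, $\PP_1$ and $\PP_2$ are trivial, and $\PP_3$ is generated by $(\sigma_1\sigma_2)^3$.

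\begin{lem}\label{splitting}
For $n\geq 4$, the group $\PP_n$ is the fundamental group of a graph of groups with $\binom n3$ vertices and $6\binom n4$ edges. Up to conjugation in $\PB_n$, each vertex group is $\PP_3\times\PP_{n-3}$ and each edge group is the group $\PP_{n-4}$ on the last $n-4$ strands.
\end{lem}

\begin{proof}
The generators other than $\sigma_3$ span $\PB_3\times\PB_{n-3}$, and those among them that commute with $\sigma_3$ span $C=\langle\sigma_1\rangle\times\PB_{n-4}$. Therefore
$$\PB_n=(\PB_3\times\PB_{n-3})*_C(C\times\langle\sigma_3\rangle).$$
Let $\PP_n$ act on the Bass--Serre tree. The orbits of the vertices of the two kinds are counted by the indices of the images of the two factors in $S_n$, which are $\binom n3$ and $n!/(4\,(n-4)!)=6\binom n4$. The intersections of $\PP_n$ with $C$ and with $C\times\langle\sigma_3\rangle$ both equal $\PP_{n-4}$. So each vertex of the second kind has valence two and the same stabilizer as its two edges, and it can be regarded as the midpoint of a single edge.
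\end{proof}

By induction, each $\PP_n$ has a finite classifying space, and $\chi(\PP_n)=-6\binom n4\chi(\PP_{n-4})$. In particular, $\chi(\PP_n)=0$ exactly when $n\equiv 3\pmod 4$.

\begin{proof}[Proof of Theorem~\ref{planar}]
Call a homomorphism $\phi\colon\PP_n\to\Z$ \emph{generic} if it is non-zero on all the conjugates in $\PB_n$ of the braids $(\sigma_i\sigma_{i+1})^3$. Such a conjugate is sent to a generator of $\PP_3$ by one of the forgetful maps and is killed by the others. Hence $\nu$ takes the values $\pm1$ on these braids and is generic.

For a group $G$ and a homomorphism $\phi\colon G\to\Z$, let $E(G,\phi)$ be the associated principal $\Z$-cover of a classifying space of $G$. It consists of $[\Z:\phi(G)]$ copies of a classifying space of $\ker\phi$. We claim that for all $n\geq 0$ and all generic $\phi$, the space $E(\PP_n,\phi)$ is homotopy equivalent to a complex with finitely many cells outside dimension $k=\lfloor n/4\rfloor$, and to a finite complex if $n\equiv 3\pmod 4$.

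For $n\leq 2$ this space is discrete, and for $n=3$ it is a finite union of lines. For $n\geq 4$, by Lemma~\ref{splitting}, it is glued from the spaces $E$ of the vertex groups and the cylinders over the spaces $E$ of the edge groups. On a vertex group $\PP_3\times\PP_{n-3}$, the homomorphism $\phi$ is non-zero on the first factor. Its kernel therefore projects isomorphically onto a subgroup of finite index in $\PP_{n-3}$, and the vertex space is equivalent to a finite complex. On an edge group, $\phi$ is generic, so the induction hypothesis applies. The cylinders contribute one cell of dimension $j+1$ for each $j$-cell of an edge space, and the claim follows.

It remains to consider $n\not\equiv 3\pmod 4$. If the kernel of an epimorphism $\PP_n\to\Z$ had finite-dimensional total rational homology, the Wang sequence would give $\chi(\PP_n)=0$, which is false. So no such kernel has a finite classifying space. By the claim, for $\ker\nu$ the infinite-dimensional homology can only occur in degree $k$.
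\end{proof}

The first group left undescribed in \cite{M} is $\PP_7$, and Genevois \cite{Gen2} has shown that it is not a right-angled Artin group. For $n=7$ and $\phi=\nu$, the above proof produces 35 vertex spaces, each a wedge of 7 circles, joined by 210 edges. Therefore $\PP_7$ is the semidirect product of a free group of rank $421$ with $\Z$.

\end{document}
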